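# Moduli spaces of simple sheaves on Calabi–Yau threefolds are global critical loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kiem and Li glued the vanishing cycle sheaves of local Chern–Simons functionals to a perverse sheaf on a moduli space $X$ of simple sheaves on a Calabi–Yau threefold. We show that the local functionals themselves glue in the $C^\infty$ category: $X$ is the critical locus of one pseudoholomorphic function on one finite-dimensional almost complex manifold. Consequently the Donaldson–Thomas perverse sheaf lifts to a sheaf of spectra. For compact $X$, Donaldson–Thomas cohomology is the cohomology of a finite spectrum, which is invariant under small deformations when $b_1(X)=0$. The main input is a vanishing theorem in real K-theory.

## 1. Introduction

Let $Y$ be a connected smooth complex projective threefold with a holomorphic volume form $\Omega$ and $H^1(\mathcal O_Y)=0$. Let $X$ be a separated, finite type, open subspace of the moduli space of simple coherent sheaves on $Y$, regarded as an analytic space. (Analytic spaces in [KL] are also Hausdorff by definition.)

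Seidel–Thomas twists identify $X$ with an open subspace of the moduli space of simple vector bundles [JS, Theorem 5.3], [KL, §6.1]. We fix such an identification. This is the only use of $H^1(\mathcal O_Y)=0$.

Following [KL], a *CS chart* $(V,f)$ is a finite-dimensional complex submanifold $V$ of the space of semiconnections, with $f$ the restricted holomorphic Chern–Simons functional, such that $\operatorname{Crit}(f)$ maps isomorphically onto an open subspace of $X$. We normalise $f$ to vanish on $\operatorname{Crit}(f)$.

### Previously known results

* Joyce and Song [JS] proved that CS charts cover $X$, and asked whether their vanishing cycle sheaves glue.
* Kiem and Li [KL] proved that they glue to a perverse sheaf, and to a mixed Hodge module, if $X^{\rm red}$ has a tautological family. Their transition maps between charts are only required to satisfy the cocycle condition on $X$.
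* Brav, Bussi, Dupont, Joyce and Szendrői [BBDJS] constructed the perverse sheaf on every oriented d-critical locus. This was extended to Artin stacks in [BBBJ], and to higher stacks and families in [KKPS].
* Orientations exist on moduli stacks of sheaves and complexes on $Y$, by Nekrasov–Okounkov [NO] and Joyce–Upmeier [JU]. So the tautological family is known to be unnecessary.
* Hennion, Holstein and Robalo [HHR] developed a general mechanism for gluing higher-categorical local invariants. It is conditional on trivialising further obstruction classes.

The unconditional results in this list produce complexes over an ordinary ring. Perverse sheaves form a 1-category, so a single 2-cocycle obstructs their gluing. To glue the charts, or vanishing cycles with coefficients in the sphere spectrum, one must control obstructions in all degrees. We do this with no additional hypothesis.

### New results

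**Definition.** A *global chart of dimension $r$* for $X$ consists of an almost complex $C^\infty$ manifold $M$ of real dimension $2r$, a $C^\infty$ function $F:M\to\mathbb C$ with complex-linear differential, and a homeomorphism $X\cong\operatorname{Crit}(F)$ with $F|_X=0$. We require:

1. $X$ is covered by open sets $M_\alpha\subset M$ with diffeomorphisms $\psi_\alpha:M_\alpha\to V_\alpha$ onto CS charts $(V_\alpha,f_\alpha)$, such that $f_\alpha\psi_\alpha=F$ and $\psi_\alpha$ is the identity on points of $X$.
2. Near each point of $X\cap M_\alpha\cap M_\beta$, the map $\psi_\beta\psi_\alpha^{-1}$ is isotopic to a biholomorphism inducing the identity of the analytic space $X$. The isotopy is through open embeddings that pull $f_\beta$ back to $f_\alpha$ and fix the points of $X$.

**Theorem A.** *$X$ has a global chart of dimension $r$ for every sufficiently large $r$.*

Let $g$ be a real function on a manifold $M$, let $j:\{g>0\}\hookrightarrow M$, and let $R$ be a spectrum. Define the sheaf of spectra
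$$\mathcal G_g(R)=\operatorname{fib}(R_M\to j_*j^*R_M).$$
The vanishing cycle sheaf of a CS chart is $\Phi_f(R)=\Sigma^{\dim V}\mathcal G_{\operatorname{Re}f}(R)|_{\operatorname{Crit}f}$. For $R=H\mathbb Q$ this is the definition in [KL, §2.1].

**Theorem B.** *A global chart determines a sheaf of spectra $\Phi$ on $X$ with the following properties.*

1. *Its stalks are finite spectra, and $(\Phi\otimes R)|_{X\cap M_\alpha}\simeq\Phi_{f_\alpha}(R)$ for every spectrum $R$.*
2. *$P=\Phi\otimes H\mathbb Q$ is a perverse sheaf. Its gluing isomorphisms are locally of geometric origin in the sense of [KL].*
3. *If $X$ is compact, there is a finite spectrum $\mathbf{DT}(X)$ with $\Gamma(X,\Phi\otimes R)\simeq\operatorname{map}(\mathbf{DT}(X),R)$ for all $R$. In particular $H^*(\mathbf{DT}(X);\mathbb Q)=\mathbb H^*(X,P)$.*
4. *If $X$ is compact, the sheaves $\Phi,\Phi'$ of any two charts constructed in §5 satisfy $\Phi'\simeq\Phi\otimes S^\xi$ for a virtual real vector bundle $\xi$ of rank zero on $X$.*

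Part 2 recovers the perverse sheaf of the Kiem–Li theorem. By part 3, Donaldson–Thomas cohomology has versions in every generalised cohomology theory, and carries Steenrod operations modulo $p$. By [Be], $\chi(\mathbf{DT}(X))$ is the numerical Donaldson–Thomas invariant. Part 4 is the analogue of the uniqueness of $P$ up to a $\mathbb Z/2$ local system.

**Theorem C.** *Let $\mathcal Y\to S$ be a smooth projective polarised family of such threefolds over a smooth variety. Let $\mathcal X\to S$ be a union of connected components of a relative moduli space of stable sheaves, proper over $S$. Suppose $H^1(X_0;\mathbb Q)=0$ for a point $0\in S$. Then $X_0$ has a global chart such that, for all $t$ near $0$ in the analytic topology, $X_t$ has a global chart with $\mathbf{DT}(X_t)\simeq\mathbf{DT}(X_0)$.*

To my knowledge, Theorem A and the spectrum-level statements in Theorems B and C are new. We do not treat stacks or moduli of complexes, and we do not claim that $M$ can be made a complex manifold.

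**Method and credit.** The Hessians of the Chern–Simons functional define a class in $KO^1(X)=KO^{-7}(X)$. This is the polarisation class of Cohen–Jones–Segal [CJS]. We show that it vanishes (§§2, 4), by refining Okounkov's Künneth argument ([NO], [KL, §6.2]) with a Real version of Atiyah's squaring operation [At]. An analogue of a spectral section [MP] then gives a global version of the CS framings of [KL], which cuts out $M$ (§5). The use of Conley indices is modelled on [Ma].

## 2. A vanishing theorem in real K-theory

**Theorem 2.1.** *Let $Y$ be any finite CW complex, $G$ a compact Lie group acting trivially on $Y$, and $Z$ a finite $G$-CW complex. Let $E$ be a $G$-equivariant Hermitian vector bundle on $Z\times Y$, and let $\operatorname{Herm}E$ be its real bundle of Hermitian endomorphisms. If $\kappa\in KO_7(Y)$ has zero complexification, then*
$$[\operatorname{Herm}E]/\kappa=0\quad\text{in }KO_G^{-7}(Z).$$

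We use Real K-theory $KR_G$ [At], with $G$ commuting with all involutions. It equals $KO_G$ when the involution $\tau$ is trivial. Write $c:KR_G\to K_G$ for the forgetful map, and $\rho:K_G\to KR_G$ for $U\mapsto U\oplus\tau^*\bar U$. Then $\rho(u\cdot cv)=\rho(u)v$.

Slant product with $\mu\in KO_*(Y)$ is natural, is linear over classes coming from the factors other than $Y$, and satisfies $\rho(u)/\mu=\rho(u/c\mu)$.

*Proof.* **Step 1: the norm.** Let $T$ be a finite $G$-CW complex and $A$ a finite pointed complex with trivial action. Write $K(T;A)=K_G(T\times A,T\times *)$, and similarly for $KR$. Let $A^{[2]}$ be $A\wedge A$ with the involution exchanging the factors.

For a bundle $V$ on $T\times A$, let $\nu(V)$ be the Real bundle on $T\times A\times A$ with fibre $V_{(t,a)}\otimes\bar V_{(t,a')}$ and Real structure $v\otimes\bar w\mapsto w\otimes\bar v$. Then
$$\nu(x+y)=\nu(x)+\nu(y)+\rho(x\boxtimes\bar y).\tag{1}$$
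The last term is symmetric and biadditive. Hence $\nu$ extends uniquely to a natural map $K_G(T\times A)\to KR_G(T\times A\times A)$ satisfying (1). It is multiplicative. Indeed this is true for bundles, and both sides of $\nu(xy)=\nu(x)\nu(y)$ are quadratic in each variable.

For any Real $G$-space or pair $S$ we have
$$KR_G^*(S\times(A\vee A))=KR_G^*(S)\oplus K^*(S;A).$$
Restriction from $S\times A\times A$ onto this group is split surjective, using pullback from $S$ and $\rho\circ\mathrm{pr}_1^*$. So its kernel is $KR^*(S;A^{[2]})$.

If $x\in K(T;A)$, both components of the restriction of $\nu(x)$ vanish. We therefore obtain a natural map
$$\nu:K(T;A)\to KR(T;A^{[2]}).$$
It is multiplicative for smash products, since by the same splitting this can be checked on cartesian products. For $A=S^0$ we have $\nu[E]=[\operatorname{Herm}E]$.

The space $(S^n)^{[2]}$ is the one-point compactification of $\mathbb C^n$ with conjugation. If $\beta$ generates $\tilde K(S^{2m})$, then $c\nu(\beta)=\beta\boxtimes\bar\beta$ is a generator. So $\nu(\beta)$ is a Real Bott class, and multiplication by it is an isomorphism.

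**Step 2: spheres and Moore spaces.** We claim that for $A=S^n$ or $A=S^n\cup_qe^{n+1}$, the nonequivariant group satisfies
$$\widetilde{KR}{}^{-6}(A^{[2]})=0.\tag{2}$$
For a sphere, Real Bott periodicity identifies the group with $KO^{-6}(\mathrm{pt})=0$. For a Moore space, use the filtration
$$(S^n)^{[2]}\subset(S^n\wedge A)\cup(A\wedge S^n)\subset A^{[2]}.$$
Its successive quotients are $(S^n)^{[2]}$, two copies of $S^{2n+1}$ exchanged by the involution, and $(S^{n+1})^{[2]}$. The outer two contribute zero. The middle one contributes $\tilde K^{-6}(S^{2n+1})=0$. This proves (2).

**Step 3: a Künneth decomposition that allows torsion.** Write $K^0(Y)\oplus K^1(Y)$ as a direct sum of cyclic groups with homogeneous generators $y_i\in K(Y;S^{n_i})$, where $n_i\in\{2,3\}$. Put $A_i=S^{n_i}$ if $y_i$ has infinite order, and $A_i=S^{n_i}\cup_{q_i}e^{n_i+1}$ if it has order $q_i$. Then $y_i$ extends to a nonequivariant class $b_i\in K(Y;A_i)$.

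Choose Spanier–Whitehead duality maps $\delta_i:S^{2m}\to A_i'\wedge A_i$ with a common large $m$. Define
$$\Theta:\bigoplus_iK^*(Z;A_i')\to K_G^*(Z\times Y),\qquad \beta\cdot\Theta((a_i))=\sum_i\delta_i^*(a_ib_i).$$
This is a map of equivariant cohomology theories in $Z$.

Suppose first that $G$ is trivial and $Z$ is a point. Duality identifies $\tilde K^*(A_i')$ with $\tilde K_*(A_i)$. Modulo periodicity this group is cyclic, of the same order as $y_i$, and generated by the bottom cell. The map $\Theta$ sends this generator to $\pm y_i$. Hence $\Theta$ is an isomorphism.

For $Z=G/H$, both sides are obtained from this case by tensoring with the representation ring $R(H)$. By induction over cells, $\Theta$ is always an isomorphism. Thus $[E]=\sum_i e_i$ with $\beta e_i=\delta_i^*(a_ib_i)$ for some classes $a_i$.

**Step 4: conclusion.** Bott's sequence $KO_6(Y)\xrightarrow{\eta}KO_7(Y)\xrightarrow{c}K_7(Y)$ is exact, so $\kappa=\eta\mu$ for some $\mu\in KO_6(Y)$. By Step 1,
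$$\nu(\beta)\cdot\big(\nu(e_i)/\mu\big)=(\delta_i^{[2]})^*\Big(\nu(a_i)\cdot\big(\nu(b_i)/\mu\big)\Big).$$
The class $\nu(b_i)/\mu$ lies in the group (2). Therefore $\nu(e_i)/\mu=0$.

By (1), $[\operatorname{Herm}E]=\sum_i\nu(e_i)+\rho(w)$ for some $w$. So $[\operatorname{Herm}E]/\mu=\rho(w/c\mu)$. This class is killed by $\eta$, because $c\eta=0$. ∎

## 3. The gauge-theoretic setting

By Nagata compactification [CLO] and triangulation [Gi], $X$ is the complement of a subcomplex in a finite simplicial complex. So it is a finite-dimensional polyhedron and deformation retracts onto a finite complex. We may treat its finitely many components separately, and we assume in §§3–5 that $X$ is connected.

Let $E$ be the underlying $C^\infty$ bundle, of rank $n$, and fix a large integer $k$. Write $\Omega^{0,q}_l$ for the space of $L^2_l$ forms of type $(0,q)$ with values in $\operatorname{End}E$. We use the following standard facts ([Ko, Chapter VII], [Mi], [JS, Chapter 9]).

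* The quotient $B$ of the space of simple $L^2_k$ semiconnections by the $L^2_{k+1}$ complex gauge group is a complex Hilbert manifold, possibly not Hausdorff. Its charts are affine slices, and $T_AB=\Omega^{0,1}_k/\bar\partial_A\Omega^{0,0}_{k+1}$.
* The zero locus of the $(0,2)$-curvature is the analytic space associated with the moduli space of simple bundles.
* In a slice centred at a smooth integrable semiconnection, the integrable points are smooth and vary continuously in the $C^\infty$ topology.

We shrink $B$ around $X$ whenever necessary. In particular, we assume that the curvature vanishes exactly on $X$.

Put
$$\mathcal F_A=\ker\big(\bar\partial_A:\Omega^{0,2}_{k-1}\to\Omega^{0,3}_{k-2}\big).$$
By Stokes' theorem, the image of this operator lies in the hyperplane $\{\gamma:\int\operatorname{tr}\gamma\wedge\Omega=0\}$. By Serre duality it equals this hyperplane on $X$, and hence near $X$. So $\mathcal F$ is a holomorphic Hilbert bundle on $B$. The pairing $\int\operatorname{tr}(w\wedge a)\wedge\Omega$ gives an injective holomorphic bundle map $\mathcal F\to T^*B$.

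By the Bianchi identity, the curvature is a holomorphic section $s$ of $\mathcal F$. As a 1-form, $s$ is locally the differential of the Chern–Simons functional. For $x\in X$, the derivative
$$D_xs=\bar\partial_x:T_xB\to\mathcal F_x$$
has kernel $\operatorname{Ext}^1(E_x,E_x)$ and cokernel $\operatorname{Ext}^2(E_x,E_x)$. It is Fredholm of index zero.

**Lemma 3.1.** *There is a separable metrisable Hilbert manifold $B'$ with a local isomorphism $p:B'\to B$ such that $p^{-1}(X)\to X$ is a homeomorphism.*

*Proof.* Choose a locally finite family of closed sets $C_a\subset X$ whose interiors cover $X$, with $C_a$ contained in a chart $O_a$ of $B$. Let $d_a$ be the norm distance on $O_a$. Choose a metric $d$ on $X$ such that every ball of radius 2 lies in some $C_a$ [Du, IX.9.4].

For $x\in X$ let $\Lambda(x)=\{a:x\in C_a\}$, a finite set. Choose $\epsilon(x)>0$ such that $d_a(x,y)<2\epsilon(x)$ implies $d(x,y)<1$, for all $a\in\Lambda(x)$ and $y\in X\cap O_a$. Let $U_x$ be the intersection over $a\in\Lambda(x)$ of the open $d_a$-balls of radius $\epsilon(x)$ about $x$.

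Suppose $d(x,x')<2$ and $U_x\cap U_{x'}\neq\emptyset$. There is some $a\in\Lambda(x)\cap\Lambda(x')$, and $d_a(x,x')<2\max(\epsilon(x),\epsilon(x'))$. So $d(x,x')<1$. It follows that gluing $U_x$ to $U_{x'}$ along $U_x\cap U_{x'}$ whenever $d(x,x')<1$ is an equivalence relation on $\bigsqcup U_x$. The quotient maps to $B$ by a local isomorphism, with exactly one point over each point of $X$.

Each point of $U_x$ has arbitrarily small neighbourhoods that are closed in every $O_a$ with $a\in\Lambda(x)$. These are closed in the quotient, because any $U_{x'}$ glued to $U_x$ lies in one such $O_a$. So the quotient is regular. Keep countably many $U_x$ covering $X$, and apply Urysohn's metrisation theorem. ∎

We replace $B$ by $B'$, which has smooth partitions of unity.

A local primitive of $s$ is locally constant on $X$. So near each point of $X$ there is a unique germ of a primitive vanishing on $X$. Since $B$ is metrisable, these germs extend to a neighbourhood of $X$ [Go, II.3.3.1]. After shrinking $B$, we have a holomorphic function
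$$F:B\to\mathbb C,\qquad dF=s,\qquad F|_X=0.$$

## 4. Admissible subbundles

Let $H\to X$ be the Hilbert bundle with fibres $H_x=\Omega^{0,1}_{1/2}/\bar\partial_x\Omega^{0,0}_{3/2}$. Its transition functions are norm continuous. The Hessian of $F$ extends to the bounded symmetric form
$$Q_x(a,a')=\int_Y\operatorname{tr}(\bar\partial_xa\wedge a')\wedge\Omega$$
on $H_x$. By Hodge theory, $Q_x$ is Fredholm with kernel $\operatorname{Ext}^1(E_x,E_x)$, and the inclusions $T_xB\subset H_x$ and $\mathcal F_x\subset H_x^*$ are dense.

Call a finite-dimensional complex subspace $W\subset H_x^*$ *admissible* if $Q_x$ is nondegenerate on the annihilator $W^\perp\subset H_x$. A nondegenerate symmetric Fredholm form is invertible. So admissibility is an open condition on $(x,W)$.

Suppose $W\subset\mathcal F_x$, and put $N=W^\perp\cap T_xB$. Then
$$W\text{ is admissible}\iff D_xs:N\to\mathcal F_x/W\text{ is an isomorphism}.\tag{3}$$
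Indeed, the map in (3) has index zero. By elliptic regularity, both sides say that no nonzero $a\in W^\perp$ has $\bar\partial_xa\in W$.

**Proposition 4.1.** *For all large $r$, there is a continuous rank $r$ subbundle of $H^*$ with admissible fibres.*

*Proof.* Choose a Hermitian metric on $H$, and write $\operatorname{Re}Q_x(u,v)=\operatorname{Re}\langle T_xu,v\rangle$. The operator $T_x$ is real-linear, self-adjoint and Fredholm, and it anticommutes with $i$. Its spectral decomposition $H_x=H_x^+\oplus H_x^0\oplus H_x^-$ therefore satisfies $H_x^-=iH_x^+$. Let $\Pi_x$ be the projection to $H_x^+$.

By Kuiper's theorem we may trivialise $H$ as a real Hilbert bundle. Then $T$ maps $X$ to the space of real self-adjoint Fredholm operators with essential spectrum of both signs. This space is connected and represents $KO^{-7}$ [AS].

The class of such a family does not depend on the metric, and is additive. It vanishes for invertible families, by Kuiper's theorem. Hence it vanishes for families whose kernels have constant dimension.

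**Step 1: $T$ is nullhomotopic.** It suffices to show that $[T]=0$ in $KO^{-7}(Z)$, where $Z\subset X$ is a finite complex and a deformation retract.

Fix $y_0\in Y$. The bundles in $X$ together with a frame at $y_0$ form a principal $PGL_n$-bundle over $X$. These framed objects have no automorphisms, so the local universal bundles glue to a $GL_n$-equivariant universal bundle. Over $Z$, reduce to a principal $PU(n)$-bundle $\tilde Z$.

We obtain a $U(n)$-equivariant bundle $\mathbb E$ on $\tilde Z\times Y$. Give it an invariant Hermitian metric that is smooth along $Y$. Then $\operatorname{Herm}\mathbb E$ descends to a real bundle $\mathcal V$ on $Z\times Y$. It has the Euclidean metric $\operatorname{tr}(vv')$, and $\mathcal V_z\otimes\mathbb C=\operatorname{End}E_z$.

On $\Omega^{0,1}_{1/2}\oplus\Omega^{0,3}_{1/2}$ consider the symmetric form
$$\hat Q_z\big((a,\gamma),(a',\gamma')\big)=\int_Y\operatorname{tr}\big(\bar\partial_za\wedge a'+(\bar\partial_z^*a)\gamma'+(\bar\partial_z^*a')\gamma\big)\wedge\Omega.$$
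The decomposition $\ker\bar\partial_z^*\oplus(\operatorname{im}\bar\partial_z\oplus\Omega^{0,3}_{1/2})$ is $\hat Q_z$-orthogonal. It is continuous in $z$ because every $E_z$ is simple. The first summand is $(H_z,Q_z)$. On the second, $\hat Q_z$ has a kernel of complex dimension one, again by simplicity. So $\operatorname{Re}\hat Q$ has class $[T]$.

Write $\operatorname{Re}\hat Q_z(u,u')=\langle D_zu,u'\rangle_{L^2}$. Here $D_z$ is a first-order, real, formally self-adjoint operator on $(\Lambda^{0,1}\oplus\Lambda^{0,3})\otimes_{\mathbb R}\mathcal V_z$. Its symbol is $\sigma(D)\otimes1$, where $D$ is the same operator for the bundle $\mathcal O_Y$.

The operator $D$ is elliptic. To see this, take a nonzero real covector with $(0,1)$-part $\zeta$, and split $\Lambda^{0,1}=\mathbb C\zeta\oplus\zeta^\perp$. The symbol form is the sum of the nondegenerate form $\zeta\wedge a\wedge a'$ on $\zeta^\perp$ and a perfect pairing between $\mathbb C\zeta$ and $\Lambda^{0,3}$.

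Thus $D$ defines a class $\kappa\in KO_7(Y)$. The index of the twisted family $D_z$ is the slant product $[\mathcal V]/\kappa$; this is the usual description of the Kasparov product of a bundle with an elliptic operator [Ka]. In the $L^2_{1/2}$ metric defined by $(1+D_z^2)^{1/2}$, the form $\operatorname{Re}\hat Q_z$ is represented by $D_z(1+D_z^2)^{-1/2}$. Hence
$$[T]=[\mathcal V]/\kappa.$$

The operator $D$ anticommutes with the complex structure $I$ of $\Lambda^{0,1}\oplus\Lambda^{0,3}$. After complexification, $\varepsilon=\sqrt{-1}\,I$ is a self-adjoint involution that commutes with functions and anticommutes with $D$. The path
$$\cos\theta\cdot D(1+D^2)^{-1/2}+\sin\theta\cdot\varepsilon,\qquad 0\le\theta\le\pi/2,$$
is a homotopy of Kasparov cycles ending at a degenerate one. So $c\kappa=0$.

By Theorem 2.1, $[T]$ maps to zero under
$$KO^{-7}(Z)=KO^{-7}_{PU(n)}(\tilde Z)\to KO^{-7}_{U(n)}(\tilde Z).$$
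This map is injective, since taking invariants of the centre is a left inverse. Hence $[T]=0$.

**Step 2: an approximate frame for $H^+$.** The image $e_x$ of $\Pi_x$ in the Calkin algebra depends continuously on $T_x$. By Step 1, $e$ is homotopic to a constant, namely the class $\bar p$ of the projection onto some closed infinite-dimensional real subspace $L$.

The invertible elements of the Calkin algebra form a locally trivial bundle over the conjugacy class of $\bar p$. Homotopy lifting gives continuous invertible elements $u_x$ with $e_x=u_x\bar pu_x^{-1}$. By the Bartle–Graves theorem, $u_x$ lifts to a continuous family of bounded operators. Restricting it to $L$ gives continuous real-linear maps $j_x:L\to H_x$ such that
$$(1-\Pi_x)j_x\text{ is compact},\qquad \Pi_xj_x:L\to H_x^+\text{ is Fredholm}.$$

The complex-linear extension $j_x^{\mathbb C}:L\otimes\mathbb C\to H_x$ is Fredholm, and
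$$\operatorname{ind}_{\mathbb C}j_x^{\mathbb C}=\operatorname{ind}_{\mathbb R}(\Pi_xj_x)-\dim_{\mathbb C}H_x^0.$$
The left side is a constant, which we call $-r$. Replacing $L$ by a hyperplane raises $r$ by one. Since $X$ has finite type, $\dim H_x^0$ is bounded. So for any sufficiently large $r$ we can arrange that
$$\operatorname{ind}(\Pi_xj_x)<-\dim_{\mathbb R}X\quad\text{for all }x.\tag{4}$$

**Step 3: general position.** The operator $T_x^+=\max(T_x,0)$ is norm continuous in $x$. It is invertible on $H_x^+$ and zero on $H_x^0\oplus H_x^-$. We claim that there is a continuous family of compact operators $K_x:L\to H_x$ such that $T_x^+(j_x+K_x)$ is injective for every $x$.

Continuous families $K$ form a Fréchet space in the compact-open topology. For compact $C\subset X$, let $\mathcal U_C$ be the set of $K$ for which injectivity holds over $C$. The operators have closed range, so injectivity means being bounded below. Hence $\mathcal U_C$ is open. By Baire's theorem, it suffices to show that each $x_0\in X$ has a compact neighbourhood $C$ with $\mathcal U_C$ dense.

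Choose $\delta>0$ so that $T_{x_0}$ has no spectrum in $(0,\delta]$. On a small compact polyhedral neighbourhood $C$, the spectral subspaces $H_x^{>\delta}\subset H_x^+$ form a continuous bundle. After shrinking $C$, the maps $\Pi_x^{>\delta}j_x$ are Fredholm of index less than $-\dim C$, by (4).

Given $K$, the same holds for $\Pi_x^{>\delta}(j_x+K_x)$. These maps are all injective on some closed subspace $L'\subset L$ of finite codimension. Dividing by $L'$ and its image gives a map of finite rank bundles over $C$, whose target rank exceeds its source rank by more than $\dim C$. An arbitrarily small perturbation makes such a map injective.

Lift this perturbation to a small finite rank change of $K$ over $C$, and extend it over $X$. The resulting family lies in $\mathcal U_C$. This proves the claim.

**Step 4: the subbundle.** Let $P_x\subset H_x^+$ be the image of $T_x^+(j_x+K_x)$. The complex-linear extension of this operator is injective and Fredholm of index $-r$. Its image $P\oplus iP$ is therefore a continuous complex subbundle of $H$ of codimension $r$. For $u,v\in P_x$, not both zero,
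$$\operatorname{Re}Q_x(u+iv,u-iv)=\operatorname{Re}Q_x(u,u)+\operatorname{Re}Q_x(v,v)>0.$$
So $Q$ is nondegenerate on $P\oplus iP$, and the annihilator of $P\oplus iP$ is admissible. ∎

**Lemma 4.2.** *Let $W^0\subset H^*$ be a continuous finite rank subbundle. As an abstract bundle, $W^0$ extends to a smooth bundle near $X$ in $B$. Its inclusion in $H^*$ can be approximated, to within any positive continuous function on $X$, by the restriction of a smooth bundle map from this extension to $\mathcal F$.*

*Proof.* The polyhedron $X$ is closed in the metrisable space $B$, so it is a neighbourhood retract. Extend a classifying map of $W^0$ by a retraction, and smooth it. Since $\mathcal F_x$ is dense in $H_x^*$, suitable approximations exist near each point of $X$. The approximation condition is convex, so a smooth partition of unity patches them. ∎

Call a smooth finite rank complex subbundle $W\subset\mathcal F$ *admissible* if its fibres over points of $X$ are admissible. By Proposition 4.1, Lemma 4.2 and openness, there is an admissible $W$ of any sufficiently large rank $r$ on a neighbourhood of $X$.

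## 5. Proof of Theorem A

Let $W$ be admissible of rank $r$, and let $N\subset TB$ be its annihilator. Let $\bar s$ be the section of $\mathcal F/W$ induced by $s$. Define
$$M_W=\{b:\ \bar s(b)=0,\ \text{and }D_b\bar s:N_b\to\mathcal F_b/W_b\text{ is an isomorphism}\}.$$
This set is open in $\bar s^{-1}(0)$, and contains $X$ by (3). By the implicit function theorem it is a smooth manifold of real dimension $2r$, and
$$TB|_{M_W}=TM_W\oplus N.\tag{5}$$

The isomorphism $TM_W\cong TB/N$ makes $M_W$ almost complex. Along $M_W$, the covector $dF=s$ lies in $W$, so it kills $N$. Therefore $d(F|_{M_W})$ is complex linear, and it vanishes exactly where $s$ does, that is, on $X$.

Suppose that $W$ is holomorphic on a small open set. There $M_W$ is a complex submanifold of a slice. By (5), restriction of covectors is an isomorphism $W|_{M_W}\to T^*M_W$, and it takes $s$ to $d(F|_{M_W})$. So the critical locus equals $s^{-1}(0)$ as an analytic space, and $M_W$ is a CS chart.

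**Lemma 5.1 (transport).** *Let $W_t$, $t\in[0,1]$, be a smooth family of admissible subbundles near a compact set $Z\subset X$. It determines a germ along $Z$ of a diffeomorphism $M_{W_0}\to M_{W_1}$ that preserves $F$ and fixes the points of $X$. This germ depends smoothly on additional parameters. If $W_t$ is holomorphic in $(t,b)$, the germ is holomorphic and induces the identity of the analytic space $X$.*

*Proof.* Let $\mathcal M=\{(t,b):b\in M_{W_t}\}$. By (5), $\partial_t$ has a unique lift to a vector field $\partial_t+v$ tangent to $\mathcal M$ with $v(t,b)\in N_{t,b}$.

Since $dF$ kills $N_t$ along $M_{W_t}$, the flow of this field preserves $F$. If $b\in X$, then $[0,1]\times\{b\}\subset\mathcal M$, so $v(t,b)=0$ by uniqueness. Hence the flow exists up to time one near $Z$, and fixes the points of $X$. Smooth dependence on parameters is standard.

In the holomorphic case, $\mathcal M$ and $v$ are holomorphic. Locally write $\bar s_t=q_t\circ s$, where $q_t$ is the quotient map. Then
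$$v=-(D\bar s_t|_{N_t})^{-1}(\partial_tq_t)(s).$$
This is linear in $s$, so $v$ vanishes on the analytic subspace $s=0$. By uniqueness of solutions of differential equations, the flow fixes every point of $X$ with values in an Artinian local algebra. So it is the identity on the analytic space $X$. ∎

Fix a global admissible $W$, and put $M=M_W$. We check the two conditions in the definition of a global chart.

**Condition 1.** Near $x\in X$, trivialise $\mathcal F$ holomorphically. Subbundles then become maps to the Grassmannian $\operatorname{Gr}_r(\mathcal F_x)$. Let $W^x$ be the constant subbundle with value $W_x$.

Join $W$ to $W^x$ by a straight segment in an affine chart of the Grassmannian. This family is constant at $x$, so it is admissible near $x$. Lemma 5.1 gives a diffeomorphism $\psi_x$ from a neighbourhood of $x$ in $M$ onto an open subset of the CS chart $M_{W^x}$. It preserves $F$ and fixes the points of $X$.

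**Condition 2.** Near a point $y\in X$ of an overlap, $\psi_{x'}\psi_x^{-1}$ is transport along a piecewise smooth path of admissible germs from $W^x$ to $W^{x'}$. Both endpoints are holomorphic.

Trivialise $\mathcal F$ holomorphically near $y$. A germ of a subbundle is admissible exactly when its value at $y$ lies in the open set of admissible points of $\operatorname{Gr}_r(\mathcal F_y)$. Subdivide the path so that, on each piece, the values at $y$ lie in a convex coordinate ball inside this open set.

At each interior subdivision point, insert a path to the constant germ, keeping the value at $y$ fixed, followed by the reverse path. This does not change the transport. The path is now a concatenation of pieces with holomorphic endpoints, each having its values at $y$ in one of the convex balls.

Deform each piece linearly, with fixed endpoints, to the straight segment between its endpoints. All the intermediate paths are admissible, so their transports form an isotopy of the required kind. The straight segments are holomorphic in $(t,b)$. By Lemma 5.1, the final transport is holomorphic and is the identity on the analytic space $X$.

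This proves Theorem A. ∎

## 6. Proof of Theorem B

Put $g=\operatorname{Re}F$ on $M$. Since $dF$ is complex linear, $\operatorname{Crit}(g)=X$. Define
$$\Phi(R)=\Sigma^r\mathcal G_g(R)|_X,\qquad\Phi=\Phi(\mathbb S).$$
All spaces on which we consider sheaves are metrisable and finite-dimensional. So equivalences of sheaves of spectra can be checked on stalks [Lu, §7.2].

### Parts 1 and 2

The construction of $\mathcal G_g$ is local and is invariant under homeomorphisms preserving $g$. So $\psi_\alpha$ identifies $\Phi(R)$ with $\Phi_{f_\alpha}(R)$.

In a CS chart, the intersection of $\{\operatorname{Re}f>0\}$ with a small ball about $x$ is homotopy equivalent to the Milnor fibre $MF_x$. Hence
$$\Phi(R)_x\simeq\Sigma^r\operatorname{map}\big(\operatorname{cone}((MF_x)_+\to S^0),R\big).$$
The Milnor fibre has the homotopy type of a finite complex. So $\Phi_x$ is finite, and the natural map $\Phi\otimes R\to\Phi(R)$ is an equivalence. This proves part 1.

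Perversity is local, so $P$ is perverse. Over a small open set $U\subset X$, the isotopy in condition 2 gives an isomorphism between the pullbacks of the two vanishing cycle complexes to $U\times[0,1]$. Pullback along $U\times[0,1]\to U$ is fully faithful [KS, §2.7]. So the two ends of the isotopy induce the same isomorphism; compare [KL, §3.1].

The gluing maps of $P$ are thus locally induced by biholomorphisms that preserve the functions and are the identity on the analytic space $X$. This is the meaning of geometric origin, and proves part 2.

### Part 3

Let $X$ be compact, and choose a Riemannian metric on $M$. Consider the upward gradient flow of $g$. Both limit sets of a relatively compact orbit lie in $X$, where $g=0$, so such an orbit is constant. Hence every compact neighbourhood of $X$ isolates $X$.

Let $\mathcal I$ be the Conley index of $X$ [Co]. It has the homotopy type of a finite pointed complex [CE], and by continuation it is independent of the metric. Define
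$$\mathbf{DT}(X)=\Sigma^{-r}\Sigma^\infty\mathcal I.$$

We construct an index pair of Gromoll–Meyer type. Choose a compact neighbourhood $C^0$ of $X$ in $g^{-1}(0)$. For small $\epsilon>0$, let $C$ be the set of points with $|g|\le\epsilon$ whose gradient line, followed towards the level $0$, ends in $C^0$ or accumulates on $X$.

The gradient is bounded below on compact sets disjoint from $X$. So a gradient segment crossing a fixed compact shell around $X$ changes $g$ by a definite amount. This has three consequences.

* For small $\epsilon$, the gradient segments in $\{|g|\le\epsilon\}$ through points of $C$ stay in a fixed compact set. By continuous dependence of orbits, $C$ is closed, and hence compact.
* A point sufficiently near $X$ cannot flow to $g^{-1}(0)\setminus C^0$. So $C$ is a neighbourhood of $X$.
* With $C^\pm=C\cap g^{-1}(\pm\epsilon)$, the flow gives
$$C\cap\{g>0\}\cong C^+\times(0,\epsilon],\qquad C\cap\{g<0\}\cong C^-\times[-\epsilon,0).$$

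Orbits leave $C$ only through $C^+$. So $(C,C^+)$ is an index pair, and $\mathcal I\simeq C/C^+$.

Write $\mathcal G=\mathcal G_g(R)$. On $C\cap\{g<0\}$ it is the constant sheaf $R$. Its compactly supported sections there vanish, because of the half-open interval factor. On $C\cap\{g\ge0\}$ it is supported on $X$. Hence $\Gamma(C,\mathcal G|_C)\simeq\Gamma(X,\mathcal G|_X)$.

Next, $(j_*j^*R_M)|_C$ is the direct image of the constant sheaf from $C\cap\{g>0\}$. This needs checking only at points of $C^0$. At points of $X$ it holds because $C$ is a neighbourhood. At other points it follows from the local product structure given by the flow. Therefore
$$\Gamma(C,\mathcal G|_C)\simeq\operatorname{fib}\big(\Gamma(C,R)\to\Gamma(C^+,R)\big)\simeq\operatorname{map}(\Sigma^\infty\mathcal I,R).$$
Shifting by $r$ proves part 3.

### Part 4

Write $\Phi_W$ for the sheaf defined by $M_W$.

**Nested subbundles.** Let $W\subset W''$ be admissible, of ranks $r$ and $r''$. Near $X$ we have $M_W\subset M_{W''}$. By (5), $U=N\cap TM_{W''}$ is a normal bundle of $M_W$ in $M_{W''}$, and $dF$ vanishes on $U$.

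At $x\in X$ we have a $Q_x$-orthogonal decomposition of complex vector spaces $N_x=U_x\oplus N''_x$. So $Q_x$ is nondegenerate on $U_x$. Take a tubular neighbourhood with fibres tangent to $U$, and apply the Morse lemma with parameters. Near $X$, it identifies $M_{W''}$ with a bundle $U^+\oplus U^-$ over $M_W$, in such a way that
$$\operatorname{Re}F=g+|u^+|^2-|u^-|^2,\qquad\operatorname{rank}U^\pm=r''-r.$$

Contracting $u^-$ shows that restriction to $u^-=0$ does not change the sheaf $\mathcal G$ along $X$. Next compare the open sets
$$\{g+|u^+|^2>0\}\ \subset\ \{g>0\}\cup\{u^+\ne0\}.$$
Work in a neighbourhood $O\times\{|u^+|<\delta\}$ with $|g|<\delta^2/2$ on $O$. Each of the two sets is the union of $\{g>0\}$ and its own part where $u^+\neq0$. Both of the latter parts are homotopy equivalent to the sphere bundle over $O$, and they have the same intersection with $\{g>0\}$. So the inclusion is a weak equivalence on a basis of neighbourhoods of each point of $X$.

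The larger set defines the sheaf of sections of the pullback of $\mathcal G_g(\mathbb S)$ supported on the zero section of $U^+$. This sheaf is $\mathcal G_g(\mathbb S)\otimes S^{-U^+}$. Hence
$$\Phi_{W''}\simeq\Phi_W\otimes S^{(r''-r)-U^+}.\tag{6}$$

**The general case.** Let $W,W'$ be admissible. On the positive spectral subbundle of $\operatorname{Re}Q|_{W^\perp}$, the form $Q$ is real and positive definite. The complexification of this subbundle is $W^\perp\subset H$. By Kuiper's theorem it has a continuous $Q$-orthonormal frame $e_1,e_2,\dots$. The subbundles
$$W_m=W\oplus\operatorname{span}\big(Q(e_1,\cdot),\dots,Q(e_m,\cdot)\big)\subset H^*$$
are admissible, and their union is dense in each fibre.

Since $X$ is compact, the orthogonal projection $W'\to W_m$ is uniformly close to the inclusion $W'\subset H^*$ for large $m$. Apply Lemma 4.2 to $W_m$, and smooth the maps from $W$ and $W'$ to it. We obtain an admissible $W''\subset\mathcal F$ and smooth bundle maps $W\to W''$ and $W'\to W''$. Over $X$ these are as close as we wish, in the norm of $H^*$, to the original inclusions.

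Linear interpolation therefore moves $W$ and $W'$ into $W''$ through admissible subbundles. By Lemma 5.1 with $Z=X$, this does not change $\Phi_W$ or $\Phi_{W'}$. Applying (6) twice proves part 4. ∎

## 7. Proof of Theorem C

**The construction with parameters.** Seidel–Thomas twists are Fourier–Mukai equivalences relative to $S$. So, near $0$, they identify $\mathcal X$ with an open subspace of the relative moduli space of simple bundles. Replace $S$ by a small ball, trivialise $\mathcal Y\to S$ smoothly, and choose a family of holomorphic volume forms $\Omega_t$.

The slices of §3 remain transverse to the gauge orbits for nearby complex structures. So the manifolds $B_t$ form a smooth Hilbert manifold $B_S$ with a submersion to $S$. The bundle $\mathcal F$ and its section $s$ are smooth on $B_S$.

The space $\mathcal X$ is homeomorphic to an open subset of $s^{-1}(0)$. Continuity of $\mathcal X\to B_S$ follows by smoothly trivialising local universal bundles. Conversely, suppose integrable semiconnections on nearby fibres converge to a given one. Twist by a large power of the polarisation, so that the limit is globally generated and has no higher cohomology. By elliptic theory the same holds nearby, and bases of holomorphic sections can be chosen to converge. The corresponding points of the relative Quot scheme then converge.

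Apply Lemma 3.1 to $\mathcal X\subset B_S$. Choose an admissible $W$ for $X_0$, and extend it smoothly near $X_0$ in $B_S$. By (3), it is admissible at nearby points of $\mathcal X$. The manifolds $M_{W_t}$ are the fibres of a submersion over $S$, which we trivialise near the compact set $X_0$.

We obtain a neighbourhood $O$ of $X_0$ in $M_{W_0}$, almost complex structures $J_t$ on $O$, and closed $J_t$-linear 1-forms $\alpha_t=s_t|_O$. By properness, for small $t$ the zero set of $\alpha_t$ is all of $X_t$.

**Exactness.** Choose a smaller neighbourhood $O'$ of $X_0$ whose inclusion in $O$ is homotopic to a map into $X_0$. Since $H^1(X_0;\mathbb C)=0$, each $\alpha_t$ is exact on $O'$. Write $\alpha_t=dF_t$, with $F_t$ smooth in $t$ and $F_0=F$.

The function $F_t$ is locally constant on $X_t$, so $F_t(X_t)$ is finite. Near $X_t$, the global chart of §5 is $F_t$ minus a locally constant function.

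**Continuation.** Choose $J_t$-invariant metrics depending smoothly on $t$, and consider the gradient flows of
$$g_{t,\theta}=\operatorname{Re}(e^{i\theta}F_t).$$
Since $dF_t$ is $J_t$-linear, each of these flows preserves $\operatorname{Im}(e^{i\theta}F_t)$.

Fix a compact neighbourhood $C\subset O'$ of $X_0$. It isolates $X_0$ at $(t,\theta)=(0,0)$. By Conley's continuation theorem [Co], it is an isolating neighbourhood with the same index for all small $(t,\theta)$. Fix such a $t$ with $X_t\subset\operatorname{int}C$.

Choose a small $\theta$ such that $z\mapsto\operatorname{Im}(e^{i\theta}z)$ is injective on $F_t(X_t)$. The two limit sets of an orbit in $C$ lie in $X_t$ and have the same value of $\operatorname{Im}(e^{i\theta}F_t)$. So they have the same value of $F_t$, and the orbit is constant. The maximal invariant set in $C$ is therefore $X_t$. Hence the index of $X_t$ for $g_{t,\theta}$ equals the index of $X_0$ for $g_{0,0}$.

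Finally, take pairwise disjoint compact neighbourhoods of the connected components of $X_t$. On each of them $F_t$ has only one critical value. So their union isolates $X_t$ for every value of $\theta$. Continuing from $\theta$ to $0$ shows that the Conley indices defining $\mathbf{DT}(X_t)$ and $\mathbf{DT}(X_0)$ are homotopy equivalent. Both charts have dimension $r$, so $\mathbf{DT}(X_t)\simeq\mathbf{DT}(X_0)$. ∎
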